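# Dynamic Deterministic Constant-Approximate Optimal Transport with $n^{\epsilon}$ Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully dynamic algorithm for transshipment, that is, for the earth mover's distance in the shortest-path metric of an undirected graph. Edges may be inserted and deleted, and supplies and demands may change. For every constant $\epsilon>0$, the algorithm deterministically maintains a $2^{\mathrm{poly}(1/\epsilon)}$-approximation of the optimal cost in $O(n^\epsilon)$ worst-case time per update. It answers queries about a transport plan of at most that cost within the same time.

To our knowledge, no constant approximation with sublinear update time was known for general graphs, even with randomization and amortization. The same method gives constant approximations for Steiner forest, metric perfect matching and $k$-median in fully dynamic graphs, and for the earth mover's distance in high dimension.

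We build on the dynamic distance oracle of Haeupler, Long and Saranurak, which stacks vertex sparsifiers whose recourse is far smaller than their compression factor. Our new ingredient compresses the *demand* in the same way: a partial flow that stays cheap relative to the optimum under any small set of updates.

## 1 Introduction

In the *transshipment* problem we are given an undirected graph $G$ with $n$ vertices, edge lengths $\ell$, and an integer $b(v)$ at each vertex. Positive values are supplies and negative values are demands. A *transport plan* matches the units of supply to the units of demand, and its cost is the sum of the distances between matched units. The minimum cost is the earth mover's distance between the two sides. In the *fully dynamic* problem, an update inserts an edge, deletes an edge, or changes an entry of $b$. After each update we must estimate the minimum cost.

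With one unit of supply, this is the dynamic distance problem. Under the 3SUM or APSP conjecture, a constant approximation therefore needs polynomial time per operation [ABKZ22]. For distances, Haeupler, Long and Saranurak [HLS24] obtained a constant approximation with $O(n^\epsilon)$ worst-case update time. Much less is known when the objective involves all $n$ vertices at once.

**Transport.** Chen, Goranci, Henzinger, Peng and Saranurak [CGH+20] gave a randomized $O(\log n\log\log n)$-approximation with $n^{2/3+o(1)}$ amortized time per operation. The dynamic tree embeddings of [FGH21] take $n^\epsilon$ time and have stretch $(\log n)^{O(1/\epsilon)}$. Nearly exact algorithms exist when edges are only inserted [CKL+24] or only deleted [BCK+24].

For dynamic point sets, a constant approximation with $n^\epsilon$ update time is known in the plane [ADIW09, GKP+25]. In high dimension the known ratio is $O_\epsilon(\log n)$ [GJK+26]. Embeddings into trees or into $\ell_1$ cannot remove the logarithm [KN06].

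**Open Question 1.1.** *Can transshipment in a fully dynamic graph be approximated within a constant factor in $n^{1-\Omega(1)}$ time per update?*

**Network Design.** Dynamic Steiner *trees* have been studied under terminal updates [LOP+15]. They have recently been studied under edge updates as well [GHMY26], using the sparsifier of [HLS24]. For Steiner *forest*, where prescribed pairs must be connected, we know of no fully dynamic algorithm with sublinear update time that avoids the loss of a tree embedding.

**Open Question 1.2.** *Is a constant factor possible for Steiner forest when both edges and pairs are inserted and deleted?*

**Our Result.** The answer to both questions is yes, with an arbitrarily small polynomial update time. Throughout, lengths are positive integers, and lengths and demands are polynomially bounded.

**Theorem 1.3.** *For every constant $\epsilon>0$, there is a deterministic fully dynamic algorithm for transshipment that maintains a number $\mathrm{Est}$ with*
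$$\mathrm{OPT}\le \mathrm{Est}\le 2^{\mathrm{poly}(1/\epsilon)}\cdot \mathrm{OPT}.$$
*Initialization on $m_0$ edges takes $O((m_0+n)n^\epsilon)$ time, and each update takes $O(n^\epsilon)$ time in the worst case. Whenever $\mathrm{OPT}$ is finite, the algorithm represents a transport plan of cost at most $\mathrm{Est}$. It returns the partner of any given unit in that plan in $O(n^\epsilon)$ time.*

**Theorem 1.4.** *With the same approximation, initialization time and update time, one can maintain the optimal cost of the following problems in a fully dynamic graph.*

1. *Minimum-weight perfect matching, in the shortest-path metric, of a fully dynamic set of vertices. The algorithm is deterministic.*
2. *Steiner forest for a fully dynamic set of pairs. The algorithm is correct with high probability over polynomially many updates, even against an adversary who sees its outputs.*

| | Input | Approximation | Update time | Deterministic? |
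|---|---|---|---|---|
| [CGH+20] | fully dynamic graph | $O(\log n\log\log n)$ | $n^{2/3+o(1)}$ | no |
| [CKL+24, BCK+24] | partially dynamic graph | $1+o(1)$ | $n^{o(1)}$ | yes |
| [GKP+25] | points in the plane | $O_\epsilon(1)$ | $n^\epsilon$ | no |
| [GJK+26] | points in $\mathbb R^d$ | $O_\epsilon(\log n)$ | $n^\epsilon$ | no |
| **Theorem 1.3** | fully dynamic graph | $O_\epsilon(1)$ | $n^\epsilon$ | yes |
| **Theorem 9.1** | points in $\mathbb R^d$ | $O_\epsilon(1)$ | $n^\epsilon$ | no |

*Table 1: Dynamic algorithms for optimal transport. Dependence on $d$ is omitted.*

### 1.1 Our Techniques

**A Hierarchy with Low Recourse.** We take our architecture from [HLS24]. Each level of their hierarchy is smaller than the previous one by a large factor, while an update at one level causes far fewer updates at the next. The number of updates caused is the *recourse*. Updates arrive in a constant number of batches, and a level is rebuilt when a batch is too large for it. We apply this scheme to whole instances, and use their dynamic vertex sparsifier to compress the graph.

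**Stable Flows.** A vertex sparsifier must keep every vertex with nonzero demand, so it may achieve no compression at all. We first route the demand onto roughly $k$ vertices. We do so at a cost within a constant factor of the cheapest routing onto *any* $k$ vertices (Theorem 4.1). Such a flow stays affordable after any $k/2$ updates, so we can freeze it. The construction uses a static approximation algorithm as a black box. It works for flows with values in a normed abelian group, which lets one proof cover both theorems.

**Relation to Earlier Ideas.** The cost of routing onto the best $k$ vertices is the benchmark in sparse recovery under the earth mover's distance [IP11]. For nonnegative demands it is the $k$-median cost. In that special case our construction resembles the ball-based selection of [MP03] and adaptive sampling [ADK09]. The new point is to handle demands that cancel. The random-radius argument we use for this follows the rounding of [CKR01]. Lazy rebuilding is standard in dynamic matching [GP13] and clustering [BCLP23], and recursive vertex sparsification also appears in [CGH+20].

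### 1.2 Applications and Future Work

**High-Dimensional Transport.** Locality-sensitive hashing turns point updates into edge updates. This improves the ratio $O_\epsilon(\log n)$ of [GJK+26] to a constant (Theorem 9.1).

**Clustering.** A constant approximation for $k$-median in graphs was recently obtained under edge insertions [CFS26]. Our hierarchy supports deletions as well, and answers a query for any $k$ in $O(k^2n^\epsilon)$ time (Theorem 9.2).

**Future Work.** Our approximation ratio is exponential in $\mathrm{poly}(1/\epsilon)$. We do not know whether ratio $O(1/\epsilon)$ is possible when the graph is fixed and only the demand changes.

**Organization.** Section 2 is an overview, and Section 3 collects definitions and cited tools. Sections 4–6 prove a general theorem for group-valued flows. Sections 7 and 8 derive Theorems 1.3 and 1.4, and Section 9 gives the remaining applications.

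## 2 Overview

**Freezing a Flow.** Suppose a flow $f$ meets the demand everywhere except on a small set $T$. When an edge is deleted, we drop its flow and record the imbalance at its two endpoints. After $k$ updates, the unmet demand lives on $|T|+O(k)$ vertices. We pass it to a vertex sparsifier on these vertices and recurse. The optima of the original and the residual instance differ by at most $\mathrm{cost}(f)$. So the scheme loses a constant factor as long as $\mathrm{cost}(f)=O(\mathrm{OPT})$.

**The Obstacle.** One update can make the optimum collapse. Take a path whose vertices alternate between unit supply and unit demand. Let its edges alternate between long and short, with a long edge at each end. The optimal flow uses every long edge. After one short edge is inserted between the ends, no long edge is needed. Yet no single part of the old flow was expensive, so removing its most expensive parts would not have helped.

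**Landmarks.** We choose $T$ so that every ball carrying a $1/(Ck)$ fraction of the cost of $f$ has a vertex of $T$ nearby, where $C$ is a large constant. We then solve the problem again, letting $T$ absorb or emit flow for free.

To compare $T$ with an arbitrary free set $S$ of size $k$, let $f^*$ be optimal for $S$. The difference $f-f^*$ carries the imbalance at $S$ to $T$. We follow it only inside a ball around each $s\in S$ whose radius is a constant fraction of $\mathrm{dist}(s,T)$, and then take shortest paths to $T$. These balls contain little of the cost of $f$. So the new cost is at most $O(\mathrm{cost}(f^*))+\mathrm{cost}(f)/2$, and $O(\log n)$ repetitions remove the second term.

**Assembling the Levels.** We use $O(1/\epsilon)$ levels, each smaller than the previous one by a factor $n^{\Theta(\epsilon)}$. Freezing has constant recourse, and we run the sparsifier with recourse $n^{O(\epsilon^2)}$. The recourse over all levels is then $n^{O(\epsilon)}$.

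## 3 Preliminaries

Graphs are undirected, and $|G|=|V(G)|+|E(G)|$. The input graph is simple, but auxiliary graphs may have parallel edges. All sizes and lengths are $n^{O(1)}$, with an exponent independent of $\epsilon$. We assume that $n$ exceeds a constant depending on $\epsilon$, since otherwise we can recompute from scratch. Balls are closed, and a ball of infinite radius is a connected component.

### 3.1 Flows in Normed Groups

A *normed group* is an abelian group $\Gamma$ with a function $\|\cdot\|:\Gamma\to\mathbb Z_{\ge0}$ that vanishes exactly at $0$ and satisfies $\|-x\|=\|x\|$ and $\|x+y\|\le\|x\|+\|y\|$. Algorithms access group elements only by addition, negation and evaluation of the norm, each at unit cost.

**Definition 3.1 (Flows).** Orient the edges of $G$ arbitrarily. A *flow* is a map $f:E(G)\to\Gamma$. Its cost is $\mathrm{cost}(f)=\sum_e\ell(e)\|f(e)\|$, and $\partial f(v)$ is its outflow minus its inflow at $v$.

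An *instance* is a pair $(G,b)$ with $b:V(G)\to\Gamma$. A flow *routes $b$ outside $S$* if $\partial f(v)=b(v)$ for every $v\notin S$. The least cost of such a flow is $\mathrm{OPT}_G(b\mid S)$, which is $\infty$ if there is none. We write $\mathrm{OPT}_G(b)$ when $S=\emptyset$, and call the instance *feasible* if this value is finite.

If $(G,b)$ is feasible, adding or subtracting a flow $f$ shows that
$$\big|\mathrm{OPT}_G(b)-\mathrm{OPT}_G(b-\partial f)\big|\le \mathrm{cost}(f).\tag{1}$$
Since lengths are at least $1$, we also have $\sum_v\|b(v)\|\le2\,\mathrm{OPT}_G(b)$.

For $X\subseteq V(G)$, let $K(G,X)$ be the graph on $X$ that joins each connected pair $u,v$ by an edge of length $\mathrm{dist}_G(u,v)$.

**Definition 3.2 (Tractable Groups).** Let $\alpha,\sigma\ge1$ be integer constants. The group $\Gamma$ is *$(\alpha,\sigma)$-tractable* if the following hold for feasible instances.

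1. If $\sum_v\|b(v)\|\le n^{O(1)}$, a deterministic *solver* finds a flow routing $b$ of cost at most $\alpha\,\mathrm{OPT}_G(b)$ in $|G|\,n^{o(1)}$ time.
2. If $b$ vanishes outside $X$, then $\mathrm{OPT}_{K(G,X)}(b)\le\sigma\,\mathrm{OPT}_G(b)$.

Transshipment is the case $\Gamma=\mathbb Z$ with the absolute value. This group is $(1,1)$-tractable. The solver is the deterministic almost-linear-time minimum-cost flow algorithm of [BCK+23], and the second property follows from path decomposition.

The solver also approximates $\mathrm{OPT}_G(b\mid T)$ for nonempty $T$: contract $T$ to one vertex with demand $-\sum_{v\notin T}b(v)$.

A graph $H$ is a *$\lambda$-sparsifier* of $X$ in $G$ if $X\subseteq V(H)$ and $\mathrm{dist}_G\le\mathrm{dist}_H\le\lambda\,\mathrm{dist}_G$ on all pairs in $X$.

**Lemma 3.3.** *Let $\Gamma$ be $(\alpha,\sigma)$-tractable, and let $H$ be a $\lambda$-sparsifier of $X$ in $G$. If $(G,b)$ is feasible and $b$ vanishes outside $X$, then*
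$$\mathrm{OPT}_G(b)/\sigma\le \mathrm{OPT}_H(b)\le\lambda\sigma\,\mathrm{OPT}_G(b).$$

*Proof.* Replacing edges by shortest paths gives $\mathrm{OPT}_G\le\mathrm{OPT}_{K(G,X)}$, and likewise for $H$. Hence
$$\mathrm{OPT}_H\le\mathrm{OPT}_{K(H,X)}\le\lambda\,\mathrm{OPT}_{K(G,X)}\le\lambda\sigma\,\mathrm{OPT}_G.$$
Similarly, $\mathrm{OPT}_G\le\mathrm{OPT}_{K(G,X)}\le\mathrm{OPT}_{K(H,X)}\le\sigma\,\mathrm{OPT}_H$. ∎

### 3.2 The Online-Batch Setting

A *batch* $\pi$ consists of $|\pi|$ unit updates. Each inserts or deletes an edge or an isolated vertex, or changes one demand. A unit update *touches* the at most two vertices involved. A change of length counts as a deletion and an insertion.

**Lemma 3.4 ([NSW17, JS21]; see [HLS24, Section 12.3]).** *Suppose a deterministic data structure has initialization time at most $t_{\rm pre}$ on every input that occurs. Suppose it handles any $t$ batches of size at most $w$, spending at most $t_{\rm upd}|\pi|$ time on each batch $\pi$, where $w\ge2\cdot6^t$. Then there is a fully dynamic algorithm with worst-case update time*
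$$O\big(4^t(t_{\rm pre}/w+w^{1/t}t_{\rm upd})\big).$$
*Its initialization costs $O(2^t)$ initializations on the initial input. After each update it points to a copy of the data structure that represents the current input and has handled at most $t$ batches.*

The reduction does not inspect the updates, so it applies equally to demand updates.

### 3.3 Covers and Vertex Sparsifiers

In both theorems below, $\delta\in(0,1)$ is a constant and the algorithm is deterministic.

**Theorem 3.5 (Neighborhood Covers [ABCP98]).** *There is an integer $\beta=O(1/\delta)$ with the following property. Given $G$ and $h\ge1$, one can compute in $|G|\,n^{O(\delta)}$ time a family of vertex sets, called clusters, such that:*

- *every ball of radius $h$ lies in some cluster;*
- *any two vertices of a cluster are within distance $\beta h$;*
- *every vertex lies in $n^{O(\delta)}$ clusters.*

**Theorem 3.6 (Dynamic Vertex Sparsifiers [HLS24, Lemma 13.4]).** *Let a graph $G$ and a terminal set $X$ undergo at most $1/\delta$ batches of insertions and deletions of edges, isolated vertices and terminals. One can explicitly maintain a $\lambda$-sparsifier $H$ of $X$ in $G$, with $\lambda=2^{\mathrm{poly}(1/\delta)}$ and $|H|\le|X|\,n^{O(\delta)}$. Initialization takes $|G|\,n^{O(\delta)}$ time, and a batch $\pi$ takes $|\pi|\,n^{O(\delta)}$ time.*

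We have scaled the lengths of $H$ by an integer to make the error one-sided. Since $H$ is explicit, the number of changes to it is at most the time spent.

## 4 Stable Flows

In Sections 4–6, $\Gamma$ is a fixed $(\alpha,\sigma)$-tractable group. This section constructs the flow that we will freeze.

**Theorem 4.1 (Stable Flows).** *Let $(G,b)$ be an instance with $\mathrm{OPT}_G(b)\le n^{O(1)}$, and let $k\ge1$. In $|G|\,n^{O(\delta)}$ time one can deterministically compute a set $T$ of at most $k\,n^{O(\delta)}$ vertices and a flow $f$ routing $b$ outside $T$, such that*
$$\mathrm{cost}(f)\le\rho\cdot\mathrm{OPT}_G(b\mid S)\qquad\text{for every } S\subseteq V(G)\text{ with }|S|\le k.$$
*Here $\rho=O(\alpha/\delta)$.*

### 4.1 Landmarks

For a flow $f$ and a vertex set $Y$, let
$$\mu_f(Y)=\sum_{v\in Y}\sum_{e\ni v}\ell(e)\|f(e)\|.$$
Thus $\mu_f(V(G))=2\,\mathrm{cost}(f)$. Put $\kappa=2\beta$, with $\beta$ from Theorem 3.5.

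**Definition 4.2.** A set $T$ is a *$z$-landmark set* for $f$ if every $v\notin T$ satisfies
$$\mu_f\big(\mathrm{Ball}(v,\mathrm{dist}(v,T)/\kappa)\big)\le z.$$

Every superset of a $z$-landmark set is again one. The name comes from [HLS24], where landmarks stand in for a moving cut. Here they stand in for the cost of a flow.

**Lemma 4.3.** *For $z>0$, a $z$-landmark set of size at most $n^{O(\delta)}\,\mathrm{cost}(f)/z$ can be computed in $|G|\,n^{O(\delta)}$ time.*

*Proof.* Apply Theorem 3.5 for $h=1,2,4,\dots$, until $h\ge|V(G)|\max_e\ell(e)$. Treat every singleton as a cluster too. From each cluster $C$ with $\mu_f(C)>z$, put one vertex into $T$. Every vertex lies in $n^{O(\delta)}$ clusters in total, which gives the size bound.

Let $v\notin T$ and $q=\mathrm{dist}(v,T)/\kappa$. It suffices to find a cluster that contains $\mathrm{Ball}(v,q)$ and misses $T$, because such a cluster has $\mu_f$-value at most $z$.

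- If $q<1$, take $\{v\}$.
- If $1\le q<\infty$, take the scale $h\in[q,2q)$ and a cluster containing $\mathrm{Ball}(v,h)$. Its vertices are within distance $\beta h<\mathrm{dist}(v,T)$ of $v$.
- If $q=\infty$, take the component of $v$, which is a cluster at the largest scale. ∎

### 4.2 Landmarks Replace Every Small Set

**Lemma 4.4.** *Suppose $f$ routes $b$ outside $T$, and $T$ is a $z$-landmark set for $f$. Then for every $S\subseteq V(G)$,*
$$\mathrm{OPT}_G(b\mid T)\le(\kappa+3)\big(\mathrm{OPT}_G(b\mid S)+z|S|\big).$$

*Proof.* Both sides are additive over components, so assume that $G$ is connected. The claim is immediate if $S\subseteq T$, so assume otherwise. If $T=\emptyset$, then $\mathrm{OPT}_G(b)\le\mathrm{cost}(f)\le z$ by the landmark property, and we are done.

Now let $T\neq\emptyset$. We may assume that $\mathrm{OPT}_G(b\mid S)$ is finite. Let $f^*$ attain it, and put $g=f-f^*$. Then $\partial g$ vanishes outside $S\cup T$.

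**The Construction.** Define
$$\tau(u)=\min_{s\in S\setminus T}\frac{\mathrm{dist}(u,s)}{\mathrm{dist}(s,T)},\qquad Y_\theta=\{u:\tau(u)\le\theta\}.$$
Choose $\theta$ uniformly from $[0,1/\kappa]$. Let $g'$ be the sum of the following flows.

1. The restriction of $g$ to the edges with both ends in $Y_\theta$.
2. For every edge $e$ with exactly one end $u\in Y_\theta$, a flow of value $x$ along a shortest path from $u$ to $T$. Here $x=\pm g(e)$ is the contribution of $e$ to $\partial g(u)$.

By construction, $\partial g'=\partial g$ on $Y_\theta\setminus T$. Outside $Y_\theta\cup T$ both are zero, because $S\setminus T\subseteq Y_\theta$. So outside $T$ we have
$$\partial(f^*+g')=\partial(f^*+g)=\partial f=b.$$

**The Cost.** Only edges with an end in $Y_{1/\kappa}$ are used in items 1 and 2. Call this edge set $E'$. The set $Y_{1/\kappa}$ is a union of at most $|S|$ of the balls in Definition 4.2. Hence
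$$\sum_{e\in E'}\ell(e)\|g(e)\|\le\mathrm{cost}(f^*)+\mu_f(Y_{1/\kappa})\le\mathrm{cost}(f^*)+z|S|.\tag{2}$$

Fix $e=\{u,v\}\in E'$ with $\tau(u)\le\tau(v)$, and let $s$ attain $\tau(u)$. Item 2 applies to $e$ exactly when $\tau(u)\le\theta<\tau(v)$. Since $\tau(v)\le\tau(u)+\ell(e)/\mathrm{dist}(s,T)$, this has probability at most $\kappa\,\ell(e)/\mathrm{dist}(s,T)$.

Since $\tau(u)\le1/\kappa$, we also have $\mathrm{dist}(u,T)\le(1+1/\kappa)\,\mathrm{dist}(s,T)$. So the expected cost of the path for $e$ is at most $(\kappa+1)\ell(e)\|g(e)\|$. Item 1 adds at most $\ell(e)\|g(e)\|$.

By (2), some $\theta$ gives $\mathrm{cost}(g')\le(\kappa+2)(\mathrm{cost}(f^*)+z|S|)$. Adding $\mathrm{cost}(f^*)$ proves the lemma. ∎

The random choice is used only to show that a cheap flow exists. The algorithm never makes it.

### 4.3 Proof of Theorem 4.1

**The Algorithm.** Put $\rho=2\alpha(\kappa+3)$ and $T_0=\emptyset$. In round $i=0,1,\dots$, use the solver to find a flow $f_i$ routing $b$ outside $T_i$, of cost $c_i\le\alpha\,\mathrm{OPT}_G(b\mid T_i)$.

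If $c_i=0$ or $2^i>c_0$, return $(f_i,T_i)$. Otherwise, put $z_i=c_i/(\rho k)$. Obtain $T_{i+1}$ by adding to $T_i$ a $z_i$-landmark set for $f_i$, computed by Lemma 4.3.

**Correctness.** There is nothing to prove if the returned cost is zero. Fix $S$ with $|S|\le k$. Applying Lemma 4.4 to $f_i$ and $T_{i+1}$ gives
$$c_{i+1}\le\frac\rho2\big(\mathrm{OPT}_G(b\mid S)+z_ik\big)=\frac\rho2\,\mathrm{OPT}_G(b\mid S)+\frac{c_i}2.$$
By induction, $c_i\le\rho\,\mathrm{OPT}_G(b\mid S)+c_0/2^i$. At termination the last term is less than $1$. The other two terms are integers, so it can be dropped.

**The Size and the Running Time.** There are $O(\log n)$ rounds. Each takes $|G|\,n^{O(\delta)}$ time and adds at most $\rho k\,n^{O(\delta)}$ vertices. ∎

## 5 Dynamic Instance Sparsifiers

We now build one level of the hierarchy. As in [HLS24], what matters is that the recourse does not depend on how much smaller the output is than the input.

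**Theorem 5.1.** *Let $(G,b)$ undergo at most $t\le1/\delta$ batches, each of size at most $k/(2t)$. Assume that $\mathrm{OPT}_G(b)\le n^{O(1)}$ initially and after every batch. For some $\gamma=n^{O(\delta)}$, one can deterministically maintain a flow $f$ on $G$, its cost, a set $X\subseteq V(G)$ and an instance $(H,b')$ with the following properties.*

1. *The residual demand $b-\partial f$ vanishes outside $X$. The demand $b'$ equals it on $X$ and is zero elsewhere.*
2. *$H$ is a $\lambda$-sparsifier of $X$ in $G$, and $|H|\le\gamma k$.*
3. *$\mathrm{cost}(f)\le\rho\,\mathrm{OPT}_G(b\mid Z)$ for every $Z\subseteq V(G)$ with $|Z|\le k$.*
4. *Initialization takes at most $\gamma|G|$ time. A batch $\pi$ takes at most $\gamma|\pi|$ time and changes $(H,b')$ by a batch of size at most $\gamma|\pi|$.*

*Proof.* **The Algorithm.** Let $(G^\circ,b^\circ)$ be the initial instance. Apply Theorem 4.1 with parameter $2k$ to obtain $(f^\circ,T)$. Let $f$ equal $f^\circ$ on the edges of $G^\circ$ that have never been deleted, and zero on all other edges.

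Let $S$ be the set of vertices touched so far, so $|S|\le k$. Put $X=(T\cup S)\cap V(G)$, and maintain $H$ by Theorem 3.6.

**Correctness.** A vertex outside $S$ has its original demand and its original incident edges. This proves property 1. Property 2 follows from $|X|\le k\,n^{O(\delta)}$.

For property 3, let $g$ be any flow routing $b$ outside $Z$ in the current graph. Define $g^\circ$ on $G^\circ$ to equal $g$ on the edges that have never been deleted, and zero elsewhere. Then $g^\circ$ routes $b^\circ$ outside $(S\cup Z)\cap V(G^\circ)$, a set of at most $2k$ vertices. Therefore
$$\mathrm{cost}(f)\le\mathrm{cost}(f^\circ)\le\rho\,\mathrm{cost}(g^\circ)\le\rho\,\mathrm{cost}(g).$$

**The Recourse and the Running Time.** A unit update changes $f$ on at most one edge. It changes $b-\partial f$ and $X$ at no more than two vertices. So the sparsifier receives a batch of size $O(|\pi|)$, and property 4 follows from Theorems 3.6 and 4.1. ∎

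## 6 The Fully Dynamic Algorithm

**Theorem 6.1.** *Let $\Gamma$ be $(\alpha,\sigma)$-tractable, and let $\epsilon>0$ be a constant. Consider an $n$-vertex instance under edge and demand updates, with $\sum_v\|b(v)\|\le n^{O(1)}$ at all times. One can deterministically maintain a number $\mathrm{Est}$ with*
$$\mathrm{OPT}_G(b)\le\mathrm{Est}\le(\alpha\sigma)^{O(1/\epsilon)}\,2^{\mathrm{poly}(1/\epsilon)}\,\mathrm{OPT}_G(b).$$
*Initialization takes $O((m_0+n)n^\epsilon)$ time, and the worst-case update time is $O(n^\epsilon)$.*

### 6.1 The Hierarchy

**Making the Input Feasible.** Let $W$ bound the lengths, let $D\ge1$ bound $\sum_v\|b(v)\|$, and put
$$U=nWD,\qquad R=2nU,\qquad\Lambda=nRD.$$
Add a root $r$ with demand $-\sum_vb(v)$, joined to every vertex by an edge of length $R$. Call the result $(G_0,b_0)$. Its optimum is at most $RD$.

If the input is feasible, routing in a spanning forest costs at most $U<R$, so the root does not change the optimum. If the input is infeasible, the new optimum is at least $R$. Our estimate will have ratio at most $n$. We can therefore report $\infty$ exactly when it is at least $R$.

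**Parameters.** For an integer $L=\Theta(1/\epsilon)$, to be fixed at the end, set
$$t=L,\qquad\delta=1/L^2,\qquad B=\lceil(n+1)^{2/L}\rceil,\qquad k_j=B^{L-1-j}\quad(0\le j<L).$$

**The Levels.** Level $j<L$ runs Theorem 5.1 on $(G_j,b_j)$ with parameter $k_j$. It produces $f_j$, $X_j$ and $(H_j,b_{j+1})$. We obtain $G_{j+1}$ from $H_j$ by omitting all edges longer than $\Lambda$. This keeps one polynomial bound on the lengths at all levels.

At level $L$, we run the solver on $(G_L,b_L)$ after every batch to obtain a flow $f_L$. With $c_j=\mathrm{cost}(f_j)$, the output is
$$\mathrm{Est}=\sum_{j=0}^L\sigma^jc_j.$$

**Handling a Batch.** Let $\pi_0$ be the batch applied to $(G_0,b_0)$. We process $j=0,1,\dots,L-1$ in order.

- If $|\pi_j|\le k_j/(2t)$, level $j$ handles $\pi_j$ and produces the batch $\pi_{j+1}$.
- Otherwise, we reinitialize level $j$ and all later levels from the current $(G_j,b_j)$, and stop.

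Over $t$ input batches, every copy of Theorem 5.1 receives at most $t$ batches, each of permitted size.

### 6.2 Correctness

Write $O_j=\mathrm{OPT}_{G_j}(b_j)$ and $A=\lambda\sigma(1+\rho)$. Since $A$ and $L$ are constants, $A^L\le n$.

**Lemma 6.2.** *Initially and after every batch, $O_j\le A^jO_0\le\Lambda$ and $c_j\le\rho\,O_j$ for all $j\le L$. Moreover, $O_j\le c_j+\sigma O_{j+1}$ for all $j<L$.*

*Proof.* We use induction on $j$. Assume $O_j\le A^jO_0$, which is trivial for $j=0$. This is at most $nRD=\Lambda$, so the instance at level $j$ is a valid input for Theorem 5.1 or the solver.

If $j=L$, the solver gives $c_L\le\alpha O_L\le\rho\,O_L$. If $j<L$, property 3 with $Z=\emptyset$ gives $c_j\le\rho\,O_j$. By Lemma 3.3 and (1),
$$\mathrm{OPT}_{H_j}(b_{j+1})\le\lambda\sigma(O_j+c_j)\le A^{j+1}O_0\le\Lambda.$$
Nonzero group elements have norm at least $1$. Thus an optimal flow in $H_j$ uses no edge longer than $\Lambda$, and $O_{j+1}=\mathrm{OPT}_{H_j}(b_{j+1})$. The other directions of (1) and Lemma 3.3 give $O_j\le c_j+\sigma O_{j+1}$. ∎

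Unrolling the last inequality, with $O_L\le c_L$, gives $O_0\le\mathrm{Est}$. The first two inequalities give
$$\mathrm{Est}\le(L+1)\,\rho\,(\sigma A)^L\,O_0.$$
Since $\lambda=2^{\mathrm{poly}(L)}$ and $\rho=O(\alpha L^2)$, this is the ratio claimed in Theorem 6.1.

### 6.3 The Running Time

We have $|G_0|\le(n+1)^2\le Bk_0$ and $|G_{j+1}|\le\gamma k_j$. Hence $|G_j|\le\gamma Bk_j$ for $j<L$, and $|G_L|\le\gamma$. Also $|\pi_j|\le\gamma^j|\pi_0|$, and a level that is not reinitialized spends at most $\gamma|\pi_j|$ time.

A reinitialization starting at level $j$ costs $O(\gamma^2Bk_j)$. It happens only when $k_j<2t|\pi_j|$, so this cost is $O(\gamma^2B|\pi_j|)$. Thus every batch takes time
$$O(\gamma^{L+2}B)\,|\pi_0|=n^{O(1/L)}|\pi_0|.$$

At initialization, $|G_{j+1}|\le\gamma|G_j|$, because the output size is at most the time spent. So initialization on $m$ edges takes $(m+n)\,n^{O(1/L)}$ time.

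Apply Lemma 3.4 with $t=L$ and $w=n^2$. The worst-case update time is $n^{O(1/L)}$. Choosing $L=\lceil C/\epsilon\rceil$ for a sufficiently large constant $C$ proves Theorem 6.1. ∎

## 7 Extension: Querying a Transport Plan

For $\Gamma=\mathbb Z$, Theorem 6.1 gives the estimate in Theorem 1.3, with $\mathrm{Est}=\sum_jc_j$. We now modify each level so that it also supports partner queries.

### 7.1 Keeping the Flow in Small Pieces

Consider a path or cycle in the support of an integer flow. If we push flow along it, the cost changes linearly until some edge reaches zero. In one of the two directions the cost does not increase, and in that direction some edge does reach zero. We call this operation *canceling*.

All cycles can be canceled in $O(|G|\log n)$ time. Insert the support edges one at a time into a dynamic forest [ST83], and cancel each cycle as it closes.

In Theorem 5.1, let $P=|V(G^\circ)|/k$. In the hierarchy, $P\le\gamma B$. We maintain the following invariant.

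> The support of $f$ is a forest in which each tree contains at most one vertex of $X$. Deleting $X$ from this forest leaves components, called *pieces*, of at most $P$ vertices.

**Initialization.** Cancel the cycles of $f^\circ$ and root the resulting trees. Repeatedly pick a lowest vertex whose remaining subtree has more than $P$ vertices, add it to $T$, and set that subtree aside. This adds at most $k$ vertices to $T$. Then cancel cycles, including loops, in the graph with $T$ contracted. This changes $\partial f$ only on $T$ and establishes the invariant.

**Updates.** Before applying a batch, we add the existing vertices that it touches to $X$, one at a time. Suppose $v$ is added, and its tree already contains a vertex $x\in X$. We cancel along the path from $v$ to $x$, which lies in the piece of $v$ except for its last vertex. This restores the invariant and changes the residual demand only at $v$ and $x$.

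Afterwards, an edge about to be deleted has both ends in $X$, so it carries no flow.

**Effect on the Bounds.** The cost of $f$ never increases. This is all that the proof of property 3 requires of $f$. The changes to $X$ and to the residual demand still number $O(|\pi|)$. So the size and recourse bounds of Theorem 5.1 still hold, and a batch takes $O((P+1)|\pi|\log n)$ additional time. The bounds of Section 6 are unchanged.

At level $L$, we cancel the cycles of $f_L$ and take $X_L=\emptyset$.

### 7.2 Proof of Theorem 1.3

**The Plan.** At level $j$, a vertex $v$ owns $|b_j(v)|$ numbered units, with the sign of $b_j(v)$. Root each tree at its vertex of $X_j$, or arbitrarily if it has none. The plan is defined by the following bottom-up process, which we never run in full.

Each vertex lists its own units and then those received from its children, in a fixed order. It matches the $i$-th positive unit with the $i$-th negative unit for as long as both exist. It sends the remaining units, which have a common sign, to its parent.

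Exactly $|f_j(e)|$ units cross an edge $e$. A root outside $X_j$ has no units left. A root $x\in X_j$ is left with exactly the $|b_{j+1}(x)|$ units that it owns at level $j+1$. So every unit is matched by level $L$.

**The Cost.** For a unit $p$ that reaches level $j$, let $p_j$ be its owner there. Let $a_j(p)$ be the distance it has traveled on earlier levels. Distances between vertices of $X_j$ are no smaller in $G_{j+1}$ than in $G_j$. By induction, any two units $p,q$ that reach level $j$ satisfy
$$\mathrm{dist}_{G_0}(p_0,q_0)\le a_j(p)+a_j(q)+\mathrm{dist}_{G_j}(p_j,q_j).\tag{3}$$
Two matched units meet at a vertex, so their distance is at most their total travel. The total travel at level $j$ is $c_j$. Hence the plan costs at most $\mathrm{Est}$. For a feasible input $\mathrm{Est}<R$, so these distances in $G_0$ are distances in $G$.

**The Query Algorithm.** Each vertex keeps a balanced search tree with prefix sums of the positive and negative amounts received from its children. When a vertex joins $X_j$, we rebuild these trees within its old piece and update one entry at its old root. This fits in the update time above.

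A unit can now be followed one step forwards or backwards in $O(\log n)$ time. We follow the queried unit forwards until it is matched, and then follow its partner backwards to level $0$. Each level contributes $O(\gamma B)$ steps, so the query takes $n^{O(1/L)}$ time. ∎

## 8 Application: Steiner Forest and Perfect Matching

The *discrete norm* on an abelian group gives every nonzero element norm $1$. The cost of a flow is then the length of its support. An edge set supports a flow routing $b$ exactly when each of its components has total demand zero.

**Lemma 8.1.** *Every abelian group with the discrete norm is $(4,2)$-tractable.*

The solver is the algorithm of Goemans and Williamson [GW95], with a coarse form of the edge splitting in [CHLP01].

*Proof.* For the second property of Definition 3.2, take a spanning tree of each component of an optimal support. Shortcutting its Euler tour gives a path through its vertices of $X$, of at most twice the length. These paths support a flow in $K(G,X)$.

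**The Solver.** Start with singleton clusters. A cluster is *active* if its total demand is nonzero. Each cluster $C$ has a variable $y_C$, which starts at zero and grows at unit rate while $C$ is a current active cluster.

Whenever an edge $e$ between different clusters has an end $v$ with $\sum_{C\ni v}y_C=\ell(e)/2$, add $e$ to a forest $F$ and merge the two clusters. By feasibility, an active cluster always has an outgoing edge. When no cluster is active, return the unique flow on $F$ that routes $b$. Let $F'$ be its support.

**Correctness.** For an edge $e$, let $y(e)$ be the sum of $y_C$ over the clusters containing exactly one end of $e$. Then $y(e)\le\ell(e)$ for every edge, and $y(e)\ge\ell(e)/2$ for $e\in F$. Every solution has an edge leaving each active cluster, so $\sum_Cy_C\le\mathrm{OPT}$.

At any moment, contracting the current clusters turns $F'$ into a forest. By flow conservation, no inactive cluster has degree one in it. The active clusters therefore have average degree at most two. Integrating over time gives $\sum_{e\in F'}y(e)\le2\sum_Cy_C$. Hence $\ell(F')\le4\,\mathrm{OPT}$.

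**The Running Time.** Each cluster keeps its half-edges in a heap, keyed by remaining slack with a common offset. A global heap holds the next event of each active cluster. Each half-edge causes at most one event. Merging smaller heaps into larger ones gives $O(|G|\log^2n)$ time. ∎

**Proof of Theorem 1.4.** For matching a vertex set $Q$, take $\Gamma=\mathbb Z_2$ and let $b$ be the indicator of $Q$. The optimum is the length of a minimum $Q$-join. This equals the weight of a minimum perfect matching of $Q$ in the shortest-path metric [EJ73]. Apply Theorem 6.1 and Lemma 8.1.

For Steiner forest, let $\Gamma$ be the vector space over $\mathbb Z_2$ with one basis vector for each pair insertion. Inserting or deleting a pair adds its basis vector to the demands of both ends. An edge set then supports a flow routing $b$ exactly when it connects every current pair. So Theorem 6.1 applies, provided that group operations are fast.

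To make them fast, replace each basis vector by an independent random string of $C\log n$ bits. Addition becomes exclusive or, and evaluating the norm becomes a zero test.

Fix the adversary's strategy and coins, and consider the execution over the true group. It is deterministic and makes polynomially many zero tests. Each nonzero element tested maps to the zero string with probability $n^{-C}$. If this never happens, the two executions agree step by step. A union bound, with $C$ a large constant, completes the proof. ∎

## 9 Application: High-Dimensional Transport and Clustering

**Theorem 9.1.** *Consider at most $n$ red and blue points in $\{1,\dots,n^{O(1)}\}^d$, with $d\le n^{O(1)}$, under the $\ell_1$ or $\ell_2$ norm. Points can be inserted and deleted in $O(d\,n^\epsilon)$ worst-case time. Whenever the two colors are equally numerous, the algorithm provides a $2^{\mathrm{poly}(1/\epsilon)}$-approximate earth mover's distance and the partner queries of Theorem 1.3. It is correct with high probability against an oblivious adversary.*

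*Proof.* We use the hashing-based spanner of [HIS13], with a separate vertex for each bucket. Let $c=\lceil1/\epsilon\rceil$, and let $C$ be a large constant. For each radius $h$, there is a random hash function, evaluable in $d\cdot\mathrm{polylog}(n)$ time, with the following guarantees [IM98, DIIM04].

- Points within distance $h$ collide with probability at least $n^{-O(\epsilon)}$.
- Points farther apart than $ch$ collide with probability at most $n^{-C}$.

For each power of two $h$ up to twice the diameter, draw $n^{O(\epsilon)}$ such functions. Create a vertex for each occupied location, whose demand is its number of red points minus its number of blue points. Create a vertex for each nonempty bucket, and join it to its locations by edges of length $ch$.

With high probability, all occupied locations $x,y$ satisfy $\|x-y\|\le\mathrm{dist}(x,y)\le4c\|x-y\|$. The graph fits in a fixed pool of $n^{1+O(\epsilon)}$ vertices, and a point update causes $n^{O(\epsilon)}$ updates to it. Apply Theorem 1.3 and rescale $\epsilon$. ∎

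For nonnegative vertex weights $w$, the $k$-median cost of a set $Z$ of at most $k$ vertices is $\sum_vw(v)\,\mathrm{dist}(v,Z)$.

**Theorem 9.2.** *A graph with polynomially bounded nonnegative integer vertex weights can be maintained under edge and weight updates in $O(n^\epsilon)$ deterministic worst-case time, so as to support the following query. Given $k\ge1$, it returns in $O(k^2n^\epsilon)$ time at most $k$ vertices whose expected $k$-median cost is within a factor $2^{\mathrm{poly}(1/\epsilon)}$ of optimal.*

*Proof.* Run the structure of Section 7 with $b=w$. Add $r$ to $T$ at every level $j<L$, which changes no bound. The negative units then stay at $r$ on these levels, and all other demands there are nonnegative.

Let $J$ be the first level with $k_J\le k$. Then $J<L$ and $|G_J|\le\gamma Bk$. We may assume that the optimal cost $M$ is finite, so $M\le U$.

**The Cost at Level $J$.** Let
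$$M_j=\min_{|Z|\le k}\ \sum_{v\ne r}b_j(v)\,\mathrm{dist}_{G_j}(v,Z\cup\{r\}).$$
Then $M_0\le M$. For $j<J$ we have $k+1\le k_j$, so property 3 of Theorem 5.1 gives $c_j\le\rho M_j$.

Moving the units to their roots raises the cost of serving them by at most $c_j$. Replacing each center by its nearest vertex of $X_j$ at most doubles that cost. Passing to $H_j$ multiplies it by at most $\lambda$. By induction the result is less than $\Lambda$, so no omitted edge is needed. Thus $M_{j+1}\le2\lambda(1+\rho)M_j$, and
$$\sum_{j<J}c_j+M_J\le2^{\mathrm{poly}(1/\epsilon)}M<R.$$
By (3), no positive unit is matched before level $J$, and none is served by $r$ in the solution attaining $M_J$.

**The Query Algorithm.** Compute all distances in $G_J$, truncated at $R$. Run the near-quadratic-time constant-factor algorithm for weighted $k$-median of [MP03] on the vertices of positive demand. This partitions the positive units into at most $k$ clusters, at total cost $O(M_J)<R$. In particular, no truncated distance is used.

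From each cluster, choose a uniformly random unit. Trace it back to level $0$ and output its owner there.

For a cluster with center $z$, inequality (3) bounds the expected cost of serving its units by
$$2\sum_{p}\big(a_J(p)+\mathrm{dist}_{G_J}(p_J,z)\big),$$
where $p$ ranges over the cluster. Summed over all clusters, this is at most $2^{\mathrm{poly}(1/\epsilon)}M$. Every distance involved is less than $R$, so it is a distance in $G$. The query takes $k^2n^{O(1/L)}$ time. ∎

## References

- [ABCP98] B. Awerbuch, B. Berger, L. Cowen, D. Peleg. Near-linear time construction of sparse neighborhood covers. *SIAM J. Comput.*, 1998.
- [ABKZ22] A. Abboud, K. Bringmann, S. Khoury, O. Zamir. Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond. STOC 2022.
- [ADIW09] A. Andoni, K. Do Ba, P. Indyk, D. Woodruff. Efficient sketches for earth-mover distance, with applications. FOCS 2009.
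- [ADK09] A. Aggarwal, A. Deshpande, R. Kannan. Adaptive sampling for $k$-means clustering. APPROX 2009.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
- [BCK+24] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, S. Sachdeva. Almost-linear time algorithms for decremental graphs: min-cost flow from duality. FOCS 2024.
- [BCLP23] S. Bhattacharya, M. Costa, S. Lattanzi, N. Parotsidis. Fully dynamic $k$-clustering in $\tilde O(k)$ update time. NeurIPS 2023.
- [CFS26] E. Cruciani, S. Forster, A. Skarlatos. Incremental $(k,z)$-clustering on graphs. Preprint, 2026.
- [CGH+20] L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020.
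- [CHLP01] R. Cole, R. Hariharan, M. Lewenstein, E. Porat. A faster implementation of the Goemans–Williamson clustering algorithm. SODA 2001.
- [CKL+24] L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. STOC 2024.
- [CKR01] G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SODA 2001.
- [DIIM04] M. Datar, N. Immorlica, P. Indyk, V. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. SoCG 2004.
- [EJ73] J. Edmonds, E. Johnson. Matching, Euler tours and the Chinese postman. *Math. Programming*, 1973.
- [FGH21] S. Forster, G. Goranci, M. Henzinger. Dynamic maintenance of low-stretch probabilistic tree embeddings with applications. SODA 2021.
- [GHMY26] J. Giliberti, M. Hajiaghayi, M. Mahdavi, X. Yang. Dynamic Steiner tree under edge updates. arXiv:2611.04506.
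- [GJK+26] G. Goranci, S. H.-C. Jiang, P. Kiss, Q. Kong, Y. Qian, E. Szilagyi. Tree embedding in high dimensions: dynamic and massively parallel. SODA 2026.
- [GKP+25] G. Goranci, P. Kiss, N. Patel, M. Seybold, E. Szilagyi, D. W. Zheng. Fully dynamic Euclidean bi-chromatic matching in sublinear update time. ICML 2025.
- [GP13] M. Gupta, R. Peng. Fully dynamic $(1+\epsilon)$-approximate matchings. FOCS 2013.
- [GW95] M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.*, 1995.
- [HIS13] S. Har-Peled, P. Indyk, A. Sidiropoulos. Euclidean spanners in high dimensions. SODA 2013.
- [HLS24] B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024. Numbering refers to the arXiv version.
- [IM98] P. Indyk, R. Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. STOC 1998.
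- [IP11] P. Indyk, E. Price. K-median clustering, model-based compressive sensing, and sparse recovery for earth mover distance. STOC 2011.
- [JS21] W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021.
- [KN06] S. Khot, A. Naor. Nonembeddability theorems via Fourier analysis. *Math. Ann.*, 2006.
- [LOP+15] J. Łącki, J. Oćwieja, M. Pilipczuk, P. Sankowski, A. Zych. The power of dynamic distance oracles: efficient dynamic algorithms for the Steiner tree. STOC 2015.
- [MP03] R. Mettu, C. G. Plaxton. The online median problem. *SIAM J. Comput.*, 2003.
- [NSW17] D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.
- [ST83] D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
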